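\documentclass[12pt,a4paper]{amsproc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bk}{\mathbf{k}}

\title[Lines of resonances and the Riemann zeros]{Lines of resonances for modular groups and the survival of the Riemann zeros under Selberg's character deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every subgroup of finite index in $SL(2,\Z)$ and every unitary character, congruent or not, the zeros of the Selberg zeta function in $\Re\beta<\frac{9}{32}$ concentrate on finitely many vertical lines. Each line carries an integer multiple of the density of the Riemann zeros. For $\Gamma_0(4)$ and Selberg's character $\chi_\alpha$ with any $0<|\alpha|\le\frac1{100}$ there is exactly one line, $\Re\beta=\frac14+\delta$, where $\delta(1-\delta)$ is the lowest eigenvalue of the Laplacian. The Riemann zeros even survive individually. Asymptotically exactly half of the zeros of $\zeta(2\beta)$, translated by $\delta$, are matched by zeros of the deformed Selberg function with an error far below their mean spacing. The same functions have $\gg T\log T$ resonances up to height $T$ within distance $18|\alpha|$ of the critical line. All results are unconditional.
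\end{abstract}

\maketitle
\setcounter{tocdepth}{3}\tableofcontents

\section{Introduction}

The non-real zeros of Selberg's zeta function to the left of the critical line $\Re\beta=\frac12$ are the resonances of the automorphic Laplacian. For a congruence group they are given by Dirichlet $L$-functions, and almost all of them lie near the line $\Re\beta=\frac14$. For a non-congruence group or character the zeta function is still the Fredholm determinant of a transfer operator \cite{CM01}, but no such formula for the resonances is available. They are expected to be distributed erratically \cite{FM12}, \cite{MMV}.

The general results on their horizontal distribution are due to Selberg \cite{Se90}, and were extended to higher dimensions by Kelmer \cite{K15}. Selberg evaluated the sum of their distances from the critical line, and he showed that only $O(T)$ of them up to height $T$ lie in a half-plane $\Re\beta<b$ with $b<\frac14$. He also introduced a family of characters $\chi_\alpha$ of $\Gamma_0(4)$, which has become the standard test case. Phillips and Sarnak \cite{PS94} studied the dissolution of cusp forms in this family. Fraczek and Mayer \cite{FM12} separated the zeros by a symmetry of the transfer operator, and Bruggeman, Fraczek and Mayer \cite{BFM13} described curves of zeros of bounded height as $\alpha\to0$. To our knowledge the asymptotic distribution of the resonances in a half-plane reaching beyond $\Re\beta=\frac14$ has not been determined for any fixed non-congruent $\chi_\alpha$.

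In this paper we show that in such a half-plane the resonances obey a rigid law, for all modular groups and all unitary characters. In $\Re\beta<\frac9{32}$ they concentrate on finitely many lines with quantized densities. Under a small deformation of the trivial character the line $\Re\beta=\frac14$ moves to the right by exactly the distance $\delta$ by which the pole of the Eisenstein series at $\beta=1$ moves to the left. It takes half of the Riemann zeros with it. This holds for each individual small $\alpha$, rational or irrational, as the height tends to infinity.

The reason is that the scattering matrix is a finite sum of translated Dirichlet $L$-functions, with harmless coefficients, plus a remainder of bounded mean square. We obtain this from the circle method for orbits of Bourgain and Kontorovich \cite{BK10} and the multiplicity argument of Sarnak and Xue \cite{SX91} and Gamburd \cite{G02}. That the lowest eigenvalue governs the averages of the coefficients in question is familiar from Vardi's work on Dedekind sums \cite{V93}. Zeros are counted in the manner of Borchsenius and Jessen \cite{BJ48}. The proportion one half has the same origin as in Selberg's work on the roots of $\zeta(w)=a$ \cite{Se92}.

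Section 2 recalls the scattering matrix and states the two main theorems. Section 3 derives the asymptotic formula for this matrix, and Section 4 deduces the existence of the lines. In Section 5 we locate the line for $\Gamma_0(N)$ and compare its resonances with the Riemann zeros. Section 6 applies the results to Selberg's character.

\section{Selberg's zeta function and its resonances for modular groups}

Let $\Gamma\ni-1$ be a subgroup of finite index in $SL(2,\Z)$, and let $\pi$ be a finite dimensional unitary representation of $\Gamma/\{\pm1\}$. The Selberg zeta function is the meromorphic continuation of
\[
Z_{\Gamma,\pi}(\beta)=\prod_{\{g\}}\prod_{k\ge0}\det\bigl(1-\pi(g)e^{-(\beta+k)l_g}\bigr).
\]
Here $\{g\}$ runs over the primitive hyperbolic classes, and $l_g$ is the length of the corresponding closed geodesic. One has $Z_{\Gamma,\pi}=Z_{SL(2,\Z),\rho}$, where $\rho$ is the induced representation \cite{V90}. We denote the space of $\rho$ by $V$.

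We write $e(x)=e^{2\pi ix}$ and $U=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The functions of Euler and M\"obius are $\varphi$ and $\mu$. Zeros are counted with multiplicity. Implied constants may depend on $\rho$ and on an arbitrarily small $\varepsilon>0$.

\subsection{The scattering matrix}

Let $\tau$ be any finite dimensional unitary representation of $SL(2,\Z)$, and let $P_\tau$ be the orthogonal projection onto the vectors fixed by $\tau(U)$. On the range of $P_\tau$ we define
\[
S_\tau(c)=\sum_{\substack{d\bmod c\\(c,d)=1}}P_\tau\,\tau\begin{pmatrix}*&*\\c&d\end{pmatrix}^{-1}P_\tau,
\qquad L_\tau(\beta)=\sum_{c\ge1}S_\tau(c)c^{-2\beta}.
\]
Suppose that $\tau(-1)=(-1)^k$ with $k\in\{0,1\}$. The scattering matrix of the Eisenstein series of weight $k$ is then $\Phi_\tau=g_kL_\tau$, where
\[
g_0(\beta)=\sqrt\pi\,\frac{\Gamma(\beta-\frac12)}{\Gamma(\beta)},\qquad
g_1(\beta)=-i\sqrt\pi\,\frac{\Gamma(\beta)}{\Gamma(\beta+\frac12)}.
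\]
We use the following standard facts \cite{R66}, \cite{H83}, \cite{V90}.

\begin{itemize}
\item[(E1)] $\Phi_\tau$ is meromorphic. It is holomorphic and unitary on $\Re\beta=\frac12$, and bounded for $\frac12\le\Re\beta\le2$, $|\Im\beta|\ge1$. In particular $\|L_\tau(\frac12+it)\|\ll(1+|t|)^{1/2}$ with an absolute constant.
\item[(E2)] For $k=1$ there are no poles in $\Re\beta>\frac12$. For $k=0$ there are finitely many. They are simple, they lie in $(\frac12,1]$, and the residue at $s$ is
\[
\bv\mapsto\sum_u\langle\bv,a(u)\rangle a(u).
\]
Here $u$ runs over an orthonormal basis of the square integrable $\tau$-automorphic eigenfunctions with eigenvalue $s(1-s)$, and $P_\tau\int_0^1u(x+iy)\,dx=a(u)y^{1-s}$.
\end{itemize}

For $\tau=\rho$ we omit the subscript. The rank $\kappa$ of $P$ is the multiplicity of the continuous spectrum. For a character it is the number of singular cusps. We assume $\kappa\ge1$ and put $\ell=\det L$, which is not identically zero by (E1). A \emph{resonance} is a zero of $Z_{\Gamma,\pi}$ with $\Re\beta<\frac12$ and $\Im\beta>0$.

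\begin{itemize}
\item[(E3)] The point $\beta$ is a resonance if and only if $1-\bar\beta$ is a zero of $\ell$, and the multiplicities agree.
\end{itemize}

Since $\ell$ is a Dirichlet series, the resonances lie in a vertical strip. Selberg's formula \cite{Se90}, \cite{K15} gives
\begin{equation}\label{selberg}
\sum_{T<\Im\beta\le2T}\Bigl(\frac12-\Re\beta\Bigr)=\frac\kappa4\,\cN(T)+O(T),
\qquad \cN(T):=\frac T\pi\log T,
\end{equation}
where the sum is over the resonances.

\subsection{The distribution of the resonances}

Let $N(b,T)$ be the number of resonances with $\Re\beta<b$ and $T<\Im\beta\le2T$. The natural unit is $\cN(T)$, which is asymptotically the number of zeros of $\zeta(2\beta)$ at these heights.

\begin{theorem}\label{lines}
For every $\Gamma$ and $\pi$ there are numbers $\frac14\le b_1<\dots<b_n<\frac9{32}$, with $n\ge0$, and positive integers $m_1,\dots,m_n$ with $\sum m_i\le\kappa$, such that
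\[
\lim_{T\to\infty}\frac{N(b,T)}{\cN(T)}=\sum_{b_i<b}m_i
\]
for all $b<\frac9{32}$ different from the $b_i$. If no non-zero vector of $V$ is fixed by a principal congruence subgroup, then all $b_i$ exceed $\frac14$.
\end{theorem}

Near the trivial character much more can be said.

\begin{theorem}\label{riemann}
Let $\chi$ be a unitary character of $\Gamma_0(N)/\{\pm1\}$ whose only singular cusp is $\infty$. Suppose that $\Phi$ has a pole at $1-\delta$ with $0<\delta<\frac1{32}$. Then the following statements hold as $T\to\infty$.
\begin{enumerate}
\item $N(b,T)/\cN(T)$ tends to $0$ for $b<\frac14+\delta$, and to $1$ for $\frac14+\delta<b<\frac12-7\delta$.
\item Consider the points $\frac\xi2+\delta$, where $\zeta(\xi)=0$ and $2T<\Im\xi\le4T$. At least $(\frac12-o(1))\cN(T)$ of them can be matched one-to-one with resonances at distance less than
\[
\frac{\exp\bigl(-(\log\log T)^{1/3}\bigr)}{\log T}.
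\]
\item For each fixed $R$, at most $(\frac12+o(1))\cN(T)$ of these points have a resonance within distance $R/\log T$.
\item For each $\eta>7\delta$, at least $(\frac17-o(1))\cN(T)$ resonances satisfy $\Re\beta\ge\frac12-\eta$ and $T<\Im\beta\le2T$.
\end{enumerate}
\end{theorem}

Both theorems rest on an asymptotic formula for the coefficients $S(c)$, which we derive first.

\section{An asymptotic formula for the scattering matrix}

\subsection{Small eigenvalues on the principal congruence subgroups}

\begin{definition}
A number $s\in(\frac12,1]$ is an \emph{exponent} of $\rho$ if for some $q$ there is a non-zero eigenfunction $u:\mathbb H\to V$ with eigenvalue $s(1-s)$ which is automorphic on $\Gamma(q)$ and square integrable on $\Gamma(q)\backslash\mathbb H$. Automorphic means that $u(gz)=\rho(g)u(z)$ for $g\in\Gamma(q)$.
\end{definition}

The next lemma is the argument of \cite{SX91}, \cite{G02} with a unitary twist.

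\begin{lemma}\label{gap}
For every $s_*>\frac56$ there is an $M$ such that all eigenfunctions with exponent $s\ge s_*$, whatever their level $q$, are automorphic on $\Gamma(M)$. In particular there are only finitely many exponents $s\ge s_*$.
\end{lemma}

\begin{proof}
The group $SL(2,\Z)$ acts on these eigenfunctions by $(gu)(z)=\rho(g)u(g^{-1}z)$. Take an irreducible subspace of an eigenspace, of dimension $m$, and let $q$ be minimal such that $\Gamma(q)$ acts trivially on it. It suffices to bound $q$.

The subspace is a tensor product of representations of the groups $SL(2,\Z/p^k)$, $p^k\|q$. The conjugates of $U^{p^{k-1}}$ generate the kernel of reduction modulo $p^{k-1}$. Hence $U$ has a primitive $q$-th root of unity $\nu$ as an eigenvalue. Conjugation by diagonal matrices yields the eigenvalues $\nu^{a^2}$ for $(a,q)=1$. Therefore $m\gg q^{1-\varepsilon}$.

Let $\phi$ be a function of the height $y$ in the standard fundamental domain with $\phi=0$ for $y\le1$, $\phi=1$ for $y\ge3$, and $|\nabla\phi|\le1$. Hardy's inequality in the cusps gives
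\[
\tfrac14\|\phi u\|^2\le\|\nabla(\phi u)\|^2=s(1-s)\|\phi u\|^2+\|u\nabla\phi\|^2 .
\]
As $s(1-s)<\frac5{36}$, at least a tenth of the mass of $u$ lies at height $y\le3$. For an orthonormal basis $u_1,\dots,u_m$ of our subspace the function $\sum|u_i|^2$ is $SL(2,\Z)$-invariant. It is thus $\gg mq^{-3}$ at some point $z$ of a fixed compact set.

Let $B$ be the ball of radius $r=3\log q$ about $z$, where $q\ge2$. The integral of $u_i$ over $B$ is $u_i(z)$ times a factor $\gg e^{sr}$. Bessel's inequality gives
\[
mq^{-3}e^{2sr}\ll\sum_{g\in\Gamma(q)}\operatorname{area}(B\cap gB)\ll e^r\sum_{g\in\Gamma(q),\ \|g\|\ll e^r}\|g\|^{-1}.
\]
By \cite{SX91} the number of $g\in\Gamma(q)$ with $\|g\|\le x$ is $\ll x^\varepsilon(x^2q^{-3}+xq^{-1}+1)$. So the right side is $\ll q^{3+\varepsilon}$, and $m\ll q^{6-6s_*+\varepsilon}$. Since $6-6s_*<1$, the level $q$ is bounded.
\end{proof}

\subsection{The coefficients of the scattering matrix}

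Put $L(\beta;a/q)=\sum_cS(c)e(ac/q)c^{-2\beta}$. We show below that these series continue meromorphically. For an exponent $s_j$ we write
\[
r_j(a/q)=2\operatorname*{Res}_{\beta=s_j}L(\beta;a/q).
\]

\begin{proposition}\label{coeff}
There are periodic matrix valued functions $A_j$ such that
\begin{equation}\label{meansq}
\sum_{c\le X}\Bigl\|S(c)-\sum_{s_j>15/16}A_j(c)\varphi(c)c^{2s_j-2}\Bigr\|^2\ll X^{11/4+\varepsilon},
\end{equation}
where $s_j$ runs over the exponents of $\rho$. If all eigenfunctions with exponent $s_j$ are automorphic on $\Gamma(M)$, then
\begin{equation}\label{Aj}
A_j(c)=\prod_{p\nmid M}\frac{p^2}{p^2-1}\prod_{p\mid(c,M)}\frac p{p-1}\sum_{a\bmod M}r_j(a/M)e(-ac/M).
\end{equation}
\end{proposition}

\begin{proof}
We fix unit vectors $v,v'\in PV$ and treat the entry $\langle S(c)v,v'\rangle$, which we again call $S(c)$. Put $s_*=\frac56+\varepsilon$, and for now let $s_j$ run over the exponents $\ge s_*$. Let $W$ be smooth, supported in $[\frac12,4]$ and equal to $1$ on $[1,2]$. Set
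\[
F(\theta)=\sum_cS(c)W(c/X)e(c\theta),\qquad Q=X^{1/4}.
\]
The major arcs are the disjoint intervals $|\theta-a/q|\le Q/(qX)$ with $q\le Q$ and $(a,q)=1$. Their complement in $\mathbb R/\Z$ is denoted by $\mathfrak m$.

\smallskip
\emph{Step 1: additive twists.} Let $\Omega_q$ be the set of primitive row vectors modulo $q$. The group $SL(2,\Z)$ acts on $\ell^2(\Omega_q)$ by right translation. Let $\tau$ be the tensor product of $\rho$ with this representation. The vectors
\[
\bv=v\otimes\mathbf 1_{(0,1)},\qquad \bv_a=v'\otimes\bigl((c,d)\mapsto e(-ac/q)\bigr)
\]
are fixed by $\tau(U)$. The definitions and the orthogonality of characters of $(\Z/q)^2$ give
\begin{equation}\label{twist}
L(\beta;a/q)=\langle L_\tau(\beta)\bv,\bv_a\rangle,\qquad
\sum_{a\bmod q}|\langle\mathbf x,\bv_a\rangle|^2\le q^2\|\mathbf x\|^2
\end{equation}
for every vector $\mathbf x$. The representation $\tau$ is the orthogonal sum of an even and an odd part, and (E1) and (E2) apply to each.

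\smallskip
\emph{Step 2: the singular series.} Let $M$ belong to $s_j$ as in the statement, and use the level $qM$ in Step 1. The components of a $\tau$-automorphic eigenfunction $u$ with exponent $s_j$ are $\rho$-automorphic on $\Gamma(qM)$, hence on $\Gamma(M)$. So the values of $u$, and also $a(u)$, are invariant under the action of $\Gamma(M)$ on the factor $\ell^2(\Omega_{qM})$. The orbits of $\Gamma(M)$ are the fibres of $\Omega_{qM}\to\Omega_M$. By (E2) the residue $r_j(a/q)$ is therefore unchanged if $e(-ac/q)$ is averaged over these fibres.

Write $a/q=a_1/q_1+a_2/q_2$ in lowest terms, with $q_1\mid M^\infty$ and $(q_2,M)=1$. Carrying out the average prime by prime gives
\[
r_j(a/q)=\mathbf 1_{q_1\mid M}\;r_j(a_1/q_1)\;\mu(q_2)\prod_{p\mid q_2}(p^2-1)^{-1}.
\]
Consequently $r_j(a/q)\ll q^{-2}$. The usual evaluation of Ramanujan sums bounds the $q$-th term in the next formula by $O((q,c)q^{-2})$. Summing the Euler product we find
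\begin{equation}\label{singular}
\mathfrak S_j(c):=\sum_{q\le Q}\ \sum_{\substack{a\bmod q\\(a,q)=1}}r_j(a/q)e(-ac/q)
=A_j(c)\frac{\varphi(c)}c+O\Bigl(\frac{c^\varepsilon}Q\Bigr),
\end{equation}
with $A_j$ as in \eqref{Aj}.

\smallskip
\emph{Step 3: the minor arcs.} For a matrix $g$ with bottom row $(c,d)$ put $f(c,d)=\rho(g)^{-1}v$. Then $f((m,n)g)=\rho(g)^{-1}f(m,n)$ for all $g\in SL(2,\Z)$.

Dissect $[0,1)$ by the Farey fractions of order $H=\lfloor\sqrt{Q/2}\rfloor$. The reduced fractions $d/c$ in a Farey interval $[a_1/q_1,a_2/q_2)$ are given by
\[
(c,d)=(m,n)g_{\mathbf q},\qquad g_{\mathbf q}=\begin{pmatrix}q_1&a_1\\q_2&a_2\end{pmatrix},
\]
with coprime $m\ge1$ and $n\ge0$. The pairs $\mathbf q=(q_1,q_2)$ are distinct and primitive, and they satisfy $q_1,q_2\le H<q_1+q_2$. Thus
\[
F(\theta)=\sum_{\mathbf q}\sum_{m,n}\langle f(m,n),\rho(g_{\mathbf q})v'\rangle\,W\Bigl(\frac{mq_1+nq_2}X\Bigr)e\bigl(\theta(mq_1+nq_2)\bigr).
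\]
Divide the pairs into $O(\log X)$ classes $H_i\le q_i<2H_i$. A class has $\ll\min(H_1,H_2)^2\ll(H_1H_2/H)^2$ members. Fix one class and put $Y_i=X/H_i$.

The weight $W$ is a function of $(m/Y_1,n/Y_2)\in[0,4]^2$ with derivatives bounded uniformly in $\mathbf q$. We expand it in a Fourier series on a larger square. The contribution of the class to $F(\theta)$ is then
\[
\ll\sum_{k\in\Z^2}(1+|k|)^{-3}\sum_{\mathbf q}\|G_k(\theta\mathbf q)\|.
\]
Here $G_k$ is a $V$-valued trigonometric polynomial on $\mathbb R^2/\Z^2$ which does not depend on $\mathbf q$. Its frequencies lie in $[0,4Y_1]\times[0,4Y_2]$ and its coefficients have norm at most $1$. For any positive measure $\nu$ the large sieve inequality gives
\[
\int\|G_k\|^2d\nu\ll(Y_1Y_2)^2\sup_{\mathcal B}\nu(\mathcal B),
\]
where $\mathcal B$ runs over the boxes with sides $1/Y_1$ and $1/Y_2$. We take for $\nu$ the sum over the class of the images of Lebesgue measure on $\mathfrak m$ under $\theta\mapsto\theta\mathbf q$.

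Suppose that $\theta\mathbf q$ and $\theta'\mathbf q'$ lie in one box, with $\theta,\theta'\in\mathfrak m$. Eliminating $\theta'$, we see that $\theta(q_1q_2'-q_2q_1')$ is within $2H^2/X\le Q/X$ of an integer. Since $|q_1q_2'-q_2q_1'|\le Q$ and $\theta\in\mathfrak m$, the determinant vanishes. Hence $\mathbf q=\mathbf q'$. Then $\theta-\theta'$ is within $1/X$ of a multiple of $1/q_1$ and of a multiple of $1/q_2$. These multiples coincide because $2H^2<X$, so they are integers. This proves $\nu(\mathcal B)\le2/X$. By Cauchy's inequality
\begin{equation}\label{minor}
\int_{\mathfrak m}|F|^2\ll(\log X)^2\max_{H_1,H_2}\frac{(H_1H_2)^2}{H^2}\,\frac{(Y_1Y_2)^2}X\ll\frac{X^3(\log X)^2}Q .
\end{equation}

\smallskip
\emph{Step 4: the major arcs.} Let $\theta=a/q+\vartheta$ with $X|\vartheta|\le K:=Q/q$, and put
\[
I_\vartheta(\beta)=\int W(x/X)e(\vartheta x)x^{2\beta-1}dx.
\]
Mellin inversion and \eqref{twist} give
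\begin{equation}\label{major}
F(\theta)=\sum_jr_j(a/q)I_\vartheta(s_j)+\langle\mathbf x_1+\mathbf x_2,\bv_a\rangle,
\end{equation}
where
\[
\mathbf x_1=\frac1\pi\int_{\mathbb R}I_\vartheta(\tfrac12+it)L_\tau(\tfrac12+it)\bv\,dt,\qquad
\mathbf x_2=\sum_{s_u<s_*}\frac{2I_\vartheta(s_u)}{g_0(s_u)}\langle\bv,a(u)\rangle a(u).
\]
The last sum is over orthonormal eigenfunctions $u$ for the even part of $\tau$, with exponents $s_u$.

Integration by parts gives $I_\vartheta(\frac12+it)\ll X(1+|t|/K)^{-2}$. Hence $\|\mathbf x_1\|\ll XK^{3/2}$ by (E1).

To bound $\mathbf x_2$, let $\mathbf x$ be an even vector fixed by $\tau(U)$, and consider
\[
E(z)=Y^{1/2}\sum_{g\in\langle\pm U\rangle\backslash SL(2,\Z)}\mathbf 1_{[Y,2Y]}(\Im gz)\,\tau(g)^{-1}\mathbf x .
\]
Unfolding shows that $|\langle E,u\rangle|\asymp Y^{1/2-s_u}|\langle\mathbf x,a(u)\rangle|$ and
\[
\|E\|^2\le\|\mathbf x\|^2\sup_{Y\le y\le2Y}\int_0^1n(x+iy)\,dx .
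\]
Here $n(z)$ counts the cosets with $|cz+d|^2\le2$ and $\langle\tau(g)\mathbf x,\mathbf x\rangle\ne0$.

For $Y=1$ the supremum is bounded. Bessel's inequality and duality then yield $\|\sum z_ua(u)\|^2\ll\sum|z_u|^2$ for all complex numbers $z_u$.

Next take $Y=q^{-2}$ and let $\mathbf x$ be the even part of $\bv$. Only rows $(c,d)\equiv\pm(0,1)\bmod q$ count. There are $O(q)$ possible $c>0$, and each contributes $O(1/q)$ to the integral. Hence $\sum_uq^{4s_u-2}|\langle\bv,a(u)\rangle|^2\ll1$.

Now $1/g_0$ is bounded on $(\frac12,1]$, we have $q\le X$, and $I_\vartheta(s)\ll_AX^{2s}(1+X|\vartheta|)^{-A}$ for $\frac12\le s\le1$ and every $A$. We obtain
\[
\|\mathbf x_2\|^2\ll X^{4s_*}q^{2-4s_*}(1+X|\vartheta|)^{-2}.
\]
By \eqref{twist} the square of the last term of \eqref{major}, integrated over all major arcs, is therefore
\begin{equation}\label{error}
\ll\sum_{q\le Q}\bigl(XQ^4q^{-2}+X^{4s_*-1}q^{4-4s_*}\bigr)\ll X^{11/4+3\varepsilon}.
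\end{equation}

\smallskip
\emph{Step 5: conclusion.} Define $F_0$ like $F$, with $\sum_j\mathfrak S_j(c)c^{2s_j-1}$ in place of $S(c)$. By Poisson summation
\[
F_0(\theta)=\sum_j\sum_{a/q\in\mathbb Q,\ q\le Q}r_j(a/q)I_{\theta-a/q}(s_j).
\]
The fractions are $X^{-1/2}$-separated, so all but the nearest one contribute $O(1)$. If we cut off each term outside its own major arc, the square of the $L^2$-norm of the change is
\[
\ll\sum_{q\le Q}q^{-3}X^3(Q/q)^{-2}\ll X^{5/2+\varepsilon}.
\]
What remains is the main term of \eqref{major}. Thus $\int_0^1|F-F_0|^2\ll X^{11/4+3\varepsilon}$ by \eqref{minor} and \eqref{error}.

Parseval's identity and \eqref{singular} now prove \eqref{meansq} for $X\le c\le2X$, with all $s_j\ge s_*$ included. The terms with $s_j\le\frac{15}{16}$ are $O(c^{7/8})$ and may be dropped. Summing over dyadic ranges finishes the proof.
\end{proof}

\subsection{Mean values}

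From now on $\E$ and the word probability refer to a variable $t$ uniformly distributed in $[T,2T]$, and $T\to\infty$.

\begin{definition}
A series $C(\beta)=\sum a(c)c^{-2\beta}$ is \emph{tame beyond} $\sigma_0$ if it continues holomorphically to $\Re\beta>\sigma_0$, $\Im\beta>1$, and if for each $\sigma>\sigma_0$
\[
\sum_c|a(c)|^2c^{-4\sigma}<\infty,\qquad
\lim_{y\to\infty}\limsup_{T\to\infty}\E\Bigl|C(\sigma+it)-\sum_{c\le y}a(c)c^{-2\sigma-2it}\Bigr|^2=0 .
\]
\end{definition}

Put $w_j=2\beta+1-2s_j$. We denote Dirichlet $L$-functions by $L(w,\psi)$. It is classical that $L(w_j,\psi)$ is tame beyond $s_j-\frac14$, and that for $\Re w_j>0$ its mean square is $\ll T^{\max(0,1-2\Re w_j)+\varepsilon}$; compare \cite[Ch.~VII]{T86}.

Let $G_j(\beta)=\sum_cA_j(c)\varphi(c)c^{-w_j-1}$, and let $M$ be a common period of the $A_j$. Write $c=c_1c_2$ with $c_1\mid M^\infty$ and $(c_2,M)=1$, and expand $A_j(c_1c_2)$ in characters of $c_2$. This gives
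\begin{equation}\label{Gj}
G_j(\beta)=\sum_\psi B_{j\psi}(w_j)L(w_j,\psi).
\end{equation}
Here $\psi$ runs over the primitive characters of conductor dividing $M$. The $B_{j\psi}(w)$ are Dirichlet series which converge absolutely for $\Re w>0$.

\begin{proposition}\label{decomp}
One has
\[
L(\beta)=\sum_{s_j>31/32}G_j(\beta)+D(\beta),
\]
where the entries of $D$ are tame beyond $\frac{23}{32}$. Moreover $\E\|D(\sigma+it)\|^2\ll1$ locally uniformly in $\sigma>\frac{23}{32}$, and
\begin{equation}\label{Dleft}
\E\|D(\sigma+it)\|^2\ll T^{1-\frac{32}7(\sigma-\frac12)+\varepsilon}\qquad(\tfrac12<\sigma\le\tfrac{23}{32}).
\end{equation}
\end{proposition}

\begin{proof}
The $G_j$ with $s_j\le\frac{31}{32}$ have the properties claimed for $D$, by \eqref{Gj}. It remains to treat $D_1(\beta)=\sum R(c)c^{-2\beta}$, where $R(c)$ is the difference in \eqref{meansq}. We may assume $\sigma<1$, since the series converges absolutely for $\sigma>\frac{15}{16}$.

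By (E1) and the convexity bound for $L(w,\psi)$ we have $D_1(\beta)\ll|\Im\beta|^{1/2}$ for $\Re\beta\ge\frac12+\varepsilon$ and $|\Im\beta|\ge1$. There are finitely many poles in this half-plane, all real. Put $Y=T^{8/7}$. In
\[
\sum_cR(c)c^{-2\beta}e^{-c/Y}=\frac1{2\pi i}\int_{(2)}D_1(\beta+z/2)\Gamma(z)Y^zdz,\qquad\beta=\sigma+it,
\]
we move the contour to $\Re z=1-2\sigma+2\varepsilon$. The poles of $D_1$ contribute exponentially little. So the left side equals $D_1(\beta)+O(T^{1/2}Y^{1-2\sigma+2\varepsilon})$.

By the mean value theorem for Dirichlet series, the terms with $c>y$ on the left have mean square
\[
\ll\sum_{c>y}\|R(c)\|^2c^{-4\sigma}\Bigl(1+\frac cT\Bigr)e^{-c/Y}
\ll\sum_{c>y}\|R(c)\|^2c^{-4\sigma}e^{-c/Y}+\frac{1+Y^{15/4-4\sigma+\varepsilon}}T .
\]
Now $TY^{2-4\sigma}=T^{-1}Y^{15/4-4\sigma}=T^{1-\frac{32}7(\sigma-\frac12)}$, and this exponent is negative for $\sigma>\frac{23}{32}$. By \eqref{meansq} the remaining sum is $\ll1+Y^{11/4-4\sigma+\varepsilon}$, and for $\sigma>\frac{11}{16}$ it converges even without the exponential factor. All assertions follow.
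\end{proof}

\section{The lines of resonances}

\subsection{Values and zeros of Dirichlet series}

Let $\omega$ be a completely multiplicative function whose values $\omega_p$ at the primes are independent and uniformly distributed on the unit circle. For a tame series put
\[
C(\sigma,\omega)=\sum a(c)\omega(c)c^{-2\sigma}.
\]
We extend this notation to polynomials in tame series. By the theorem of Kronecker and Weyl, finitely many values $C(\sigma+it)$ converge jointly in distribution to the $C(\sigma,\omega)$. The next lemma uses an argument of Helson \cite{H69}.

\begin{lemma}\label{nonzero}
Let $C$ be a polynomial in series with $\sum|a(c)|^2c^{-4\sigma}<\infty$ for all $\sigma>\sigma_0$. If $C$ is not zero as a Dirichlet series, then $C(\sigma,\omega)\ne0$ almost surely for each $\sigma>\sigma_0$. If the series are tame, $\log|C(\sigma+it)|$ is therefore bounded in probability.
\end{lemma}

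\begin{proof}
By the theorem of Rademacher and Menshov, all the series converge almost surely in $\Re\beta>\sigma_0$. Then $C(\beta,\omega)$ is holomorphic and not identically zero. So $C(\sigma+iy,\omega)\ne0$ for almost all $(y,\omega)$. The law of this variable does not depend on $y$.
\end{proof}

\begin{lemma}\label{count}
Let $\sigma_0\ge\frac12$. Suppose that $\log|\ell(\sigma+it)|/\log T$ tends in probability to a number $h(\sigma)$ for almost all $\sigma>\sigma_0$. Then $h$ agrees almost everywhere with a convex function, and for $\phi\in C_c(\sigma_0,\infty)$
\[
\frac1{\cN(T)}\sum_{\substack{\ell(\beta)=0\\T<\Im\beta\le2T}}\phi(\Re\beta)\longrightarrow\frac12\int\phi\,dh' .
\]
\end{lemma}

\begin{proof}
The functions $u_t(\beta)=\log|\ell(\beta+it)|/\log T$ are subharmonic in $\Re\beta>\sigma_0$, $|\Im\beta|<2$. They are uniformly bounded above by (E1), and uniformly bounded below at a fixed large real point. Hence they form a relatively compact family in $L^1_{\rm loc}$ \cite[Theorem~4.1.9]{Ho90}. In particular they are locally uniformly integrable.

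By hypothesis $u_t(\beta)\to h(\Re\beta)$ in measure with respect to $(t,\beta)$. Thus $\E u_t\to h(\Re\beta)$ in $L^1_{\rm loc}$. We take Laplacians and test against $\phi(\Re\beta)\phi_1(\Im\beta)$, where $\int\phi_1=1$. This gives the claim, because $\Delta\log|\ell|$ is $2\pi$ times the counting measure of the zeros. By the same compactness, the zeros near the heights $T$ and $2T$ contribute only $O(\log T)$.
\end{proof}

\subsection{Proof of Theorem \ref{lines}}

Remove the points $s_j-\frac14$ from $(\frac{23}{32},\infty)$, and let $J$ be one of the remaining intervals. By Proposition \ref{decomp} and \eqref{Gj},
\[
\ell(\beta)=\sum_{|\bk|\le\kappa}C_\bk(\beta)\prod_{j,\psi}L(w_j,\psi)^{k_{j\psi}}.
\]
The product contains only those $j$ for which $\Re w_j<\frac12$ when $\Re\beta\in J$. The $C_\bk$ are polynomials in series which are tame beyond $\inf J$. We omit the $C_\bk$ which vanish identically, and put
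\[
h_\bk(\sigma)=\sum_{j,\psi}2k_{j\psi}\bigl(s_j-\tfrac14-\sigma\bigr),\qquad h=\max_\bk h_\bk .
\]
We claim that $\log|\ell(\sigma+it)|/\log T\to h(\sigma)$ in probability for all but finitely many $\sigma\in J$.

Fix a $\sigma$ at which all maximal $h_\bk$ are the same linear function. Let $\mathcal K$ be the set of the corresponding $\bk$. They all have the same degree $|\bk|$. The functional equation and Stirling's formula give
\[
L(w_j,\psi)=\epsilon_\psi\,q_\psi^{1/2-w_j}(t/\pi)^{1/2-\Re w_j}e^{i\vartheta(t)}(1+o(1))\,L(1-w_j,\bar\psi).
\]
Here $q_\psi$ is the conductor, $|\epsilon_\psi|=1$, and the real number $\vartheta(t)$ depends on neither $j$ nor $\psi$. Hence $t^{-h(\sigma)}|\ell(\sigma+it)|$ converges in distribution to the modulus of
\[
\Xi(\omega)=\sum_{\bk\in\mathcal K}c_\bk\,\omega(q_\bk)\,C_\bk(\sigma,\omega)\prod_{j,\psi}\prod_p\Bigl(1-\frac{\bar\psi(p)p^{\Re w_j-1}}{\omega_p}\Bigr)^{-k_{j\psi}},
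\]
with constants $c_\bk\ne0$ and integers $q_\bk\mid M^\infty$. The Euler products converge almost surely to non-zero limits. The claim follows once we show that $\Xi\ne0$ almost surely.

Consider the finitely many triples $i=(j,a,\nu)$, where $a\in(\Z/M)^\times$ and $\nu$ is a $\varphi(M)$-th root of unity. Put
\[
n_i(\bk)=\sum_{\psi:\ \bar\psi(a)=\nu}k_{j\psi}.
\]
These numbers determine the sums $\sum_\psi k_{j\psi}\bar\psi(a)$, hence $\bk$. Let $\bk^*\in\mathcal K$ maximize $(n_i)_i$ lexicographically. For every other $\bk\in\mathcal K$ some $n_i(\bk)$ is smaller than $n_i(\bk^*)$.

For each triple choose a separate large prime $p_i\equiv a\bmod M$, and put $z_i=\nu p_i^{\Re w_j-1}$. For almost all values of $\omega$ at the other primes, the $C_\bk(\sigma,\omega)$ are holomorphic in the variables $\omega_{p_i}$ near the closed unit polydisc. This follows from the square summability at a point of $J$ to the left of $\sigma$. So $\Xi$ is meromorphic there.

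The Euler factor at $p_i$ of the term $\bk$ has a pole of order exactly $n_i(\bk)$ at $z_i$. Therefore only $\bk^*$ contributes to the coefficient of $\prod_i(\omega_{p_i}-z_i)^{-n_i(\bk^*)}$ in the Laurent expansion of $\Xi$. Up to a non-zero factor, this coefficient is $C_{\bk^*}(\sigma,\omega)$ evaluated at $\omega_{p_i}=z_i$.

This evaluation turns each tame series into a series over the $c$ prime to the $p_i$, with coefficients
\[
\sum_{e_i\ge0}a\Bigl(c\prod p_i^{e_i}\Bigr)\prod\bigl(z_ip_i^{-2\sigma}\bigr)^{e_i}.
\]
By Cauchy's inequality the new series satisfy the hypothesis of Lemma \ref{nonzero}, and each new coefficient tends to $a(c)$ as the $p_i$ tend to infinity. So for large $p_i$ a given non-zero coefficient of $C_{\bk^*}$ stays non-zero. By Lemma \ref{nonzero} our Laurent coefficient is almost surely non-zero. A meromorphic function which is not identically zero vanishes only on a null set of the torus $|\omega_{p_i}|=1$. Hence $\Xi\ne0$ almost surely, and the claim is proved.

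The function $h$ on $(\frac{23}{32},\infty)$ has finitely many linear pieces, with slopes in $\{0,-2,\dots,-2\kappa\}$. It vanishes to the right of all the points $s_j-\frac14$, and so for $\sigma>\frac34$. By Lemma \ref{count} it is convex. If its slope jumps by $2m_i$ at $1-b_i$, then Lemma \ref{count} and (E3) give the limit in the theorem.

Finally, eigenfunctions with exponent $1$ are constant. If no principal congruence subgroup fixes a non-zero vector, then all $s_j$ are less than $1$, and all $b_i$ exceed $\frac14$. \qed

\section{The Riemann zeros among the resonances of $\Gamma_0(N)$}

In this section $\chi$ and $\delta$ are as in Theorem \ref{riemann}. We use Selberg's theorem \cite{Se65} that on a congruence surface the spectrum of the Laplacian orthogonal to the constants lies in $[\frac3{16},\infty)$.

\subsection{The position of the line}

\begin{lemma}\label{two}
For any unitary character of $\Gamma(q)$ the Laplacian has at most one eigenvalue $\le\frac1{32}$, counted with multiplicity.
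\end{lemma}

\begin{proof}
Normalize the area to be $1$. Let $\bu$ be the column formed by two orthonormal eigenfunctions, with eigenvalues $\lambda_1$ and $\lambda_2$. The matrix function $\Psi=\bu\bu^*/|\bu|$, set equal to $0$ where $\bu=0$, is $\Gamma(q)$-invariant. In the Hilbert--Schmidt norm $|\Psi|=|\bu|$ and $|\nabla\Psi|^2\le2|\nabla\bu|^2$.

Its mean value $\Psi_0$ is positive semidefinite with trace at most $\sqrt2$. Its eigenvalues are at most $1$, since $x^*\Psi x\le|x^*\bu|$ for unit vectors $x$. Hence $|\Psi_0|^2\le1+(\sqrt2-1)^2$. Selberg's theorem gives
\[
2(\lambda_1+\lambda_2)\ge\tfrac3{16}\bigl(2-|\Psi_0|^2\bigr)\ge\tfrac38(\sqrt2-1)>\tfrac18 .\qedhere
\]
\end{proof}

\begin{proposition}\label{zetaplus}
With $w=2\beta+2\delta-1$ one has
\[
\ell(\beta)=B(w)\zeta(w)+D(\beta),\qquad
B(w)=\frac{AN^{-w}}{\zeta(w+1)}\prod_{p\mid N}\bigl(1-p^{-w-1}\bigr)^{-1}.
\]
Here $A\ne0$ is a constant, and $D\not\equiv0$ has the properties in Proposition \ref{decomp}.
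\end{proposition}

\begin{proof}
The pole at $s_0=1-\delta$ gives an eigenfunction $u_0$ for $\chi$ with eigenvalue less than $\frac1{32}$. For $N\mid q$ the restriction of $\rho$ to $\Gamma(q)$ is a sum of conjugates of $\chi$, and each has a translate of $u_0$ as an eigenfunction. By Lemma \ref{two} there are no further eigenfunctions with exponent $>\frac{31}{32}$. So $s_0$ is the only such exponent, and \eqref{Aj} holds for it with $M=N$.

The space $PV$ is spanned by the trivial coset, so $S(c)=0$ unless $N\mid c$. Hence $r_0(a/N)=r_0(0)\ne0$ for all $a$, and $A_0(c)$ is a non-zero multiple of $\mathbf 1_{N\mid c}$. Summing $\sum_{N\mid c}\varphi(c)c^{-w-1}$ gives the formula.

If $D$ were zero, the mean square of $\ell$ on $\Re\beta=\frac12$ would be $\ll T^{1-4\delta+\varepsilon}$. But $|\ell(\frac12+it)|^2\asymp t$ by (E1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{riemann}, (1) and (4)]
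For $\sigma>\frac34-\delta$, Lemma \ref{nonzero} shows that $\log|\ell(\sigma+it)|$ is bounded in probability. For $\frac12<\sigma<\frac34-\delta$ we have
\[
|B(w)\zeta(w)|\asymp T^{\frac32-2\delta-2\sigma}|\zeta(1-\bar w)|,
\]
and $\log|\zeta(1-\bar w)|$ is bounded in probability by the same lemma. The exponent of $T$ is positive. It exceeds $\frac12-\frac{16}7(\sigma-\frac12)$ exactly when $\sigma>\frac12+7\delta$. In that range $D$ is negligible by Proposition \ref{decomp}. So Lemma \ref{count} applies with $\sigma_0=\frac12+7\delta$ and $h(\sigma)=\max(0,\frac32-2\delta-2\sigma)$. This proves (1).

Let $7\delta<\eta<\frac14-\delta$. By (1) the resonances with $\Re\beta<\frac12-\eta$ contribute $(\frac14-\delta+o(1))\cN(T)$ to \eqref{selberg}. The others contribute $(\delta+o(1))\cN(T)$, and each contributes at most $\eta$. Letting $\eta$ decrease to $7\delta$ proves (4).
\end{proof}

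\subsection{Individual zeros}

Put $a(w)=D(\beta)/B(w)$. By (E3) and Proposition \ref{zetaplus}, a zero $w$ of $\zeta+a$ near $\Re w=\frac12$ corresponds to the resonance $\frac12(1-\bar w)+\delta$. The map $\xi\mapsto1-\bar\xi$ permutes the non-trivial zeros of $\zeta$ and preserves their heights. So it suffices to compare the zeros of $\zeta$ with those of $\zeta+a$.

In this subsection $t$ is uniformly distributed in $[2T,4T]$. We put $\Lambda=\log T$ and $z_\xi=(\xi-\frac12-it)\Lambda$. We need three unconditional theorems of Selberg and Fujii.

\begin{itemize}
\item[(Z1)] $\log|\zeta(\frac12+it)|/\sqrt{\frac12\log\log T}$ converges in distribution to the standard normal law \cite{Se92}, \cite{RS17}.
\item[(Z2)] $\sum_{0<\Im\xi\le T}|\Re\xi-\frac12|=O(T)$ \cite[\S9.24]{T86}.
\item[(Z3)] Fix $R\ge2$, and let $n(t)$ be the number of zeros with $t<\Im\xi\le t+R/\Lambda$. Then $\E|n(t)-R/2\pi|^2\ll\log R$ for large $T$, with an absolute constant \cite{F74}, \cite[\S9.25]{T86}.
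\end{itemize}

\begin{lemma}\label{local}
For $R\ge2$ and $\eta>0$ there is a $K$ such that for large $T$ the following holds with probability at least $1-\eta$. At most $K$ zeros satisfy $|z_\xi|\le8R$. Moreover, for $|z|\le4R$ and $w=\frac12+it+z/\Lambda$,
\[
K^{-1}\le|a(w)|\le K,\qquad
K^{-1}\le\frac{|\zeta(w)|}{|\zeta(\frac12+it)|\prod_{|z_\xi|\le8R}|z-z_\xi|}\le K .
\]
\end{lemma}

\begin{proof}
The line $\Re w=\frac12$ corresponds to $\sigma=\frac34-\delta>\frac{23}{32}$. Near this line $|B|$ is bounded above and below. Hence $\log|a(\frac12+it)|$ is bounded in probability by Lemma \ref{nonzero}. By Proposition \ref{decomp} and Cauchy's estimates, so is the supremum of $|a'|$ on a small fixed disc about $\frac12+it$. This gives the bounds for $a$.

Let $\xi$ run over the $O(\Lambda)$ zeros with $|\Im\xi-\lfloor t\rfloor|\le3$. For $|w-\frac12-it|\le1$ one has $\zeta'(w)/\zeta(w)=\sum(w-\xi)^{-1}+O(\Lambda)$ \cite[\S9.6]{T86}. Hence
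\begin{equation}\label{product}
\zeta(\tfrac12+it+z/\Lambda)=\zeta(\tfrac12+it)\,e^{O(|z|)}\prod_\xi(1-z/z_\xi).
\end{equation}

For any $m$ points $p_k\in\mathbb C$, the set of real $t$ with $|\sum(t-p_k)^{-1}|>\lambda$ has measure $O(m/\lambda)$. This is Kolmogorov's weak type inequality for the Hilbert transform, applied to a sum of Poisson kernels and point masses. Using it on each unit interval, we see that $\sum z_\xi^{-1}$ is bounded in probability.

So is $\sum|z_\xi|^{-2}$. Indeed, outside an event of probability $O(\lambda)$ all $|\Im z_\xi|$ are at least $\lambda$, and there the sum has expectation $O(1/\lambda)$.

Suppose both sums are bounded. Then the number of $z_\xi$ in $|z|\le8R$ is bounded, and these points are bounded away from $0$. The logarithm of the product in \eqref{product} over the remaining zeros is $-z\sum z_\xi^{-1}+O(R^2\sum|z_\xi|^{-2})$, which is also bounded. The lemma follows.
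\end{proof}

\begin{proof}[Proof of Theorem \ref{riemann}, (2) and (3)]
Fix $R$ and $\eta$, and put
\[
Y=\exp\bigl((\log\log T)^{2/5}\bigr),\qquad r=\exp\bigl(-2(\log\log T)^{1/3}\bigr).
\]
Let $E_+$ and $E_-$ be the sets of $t$ for which the conclusion of Lemma \ref{local} holds and $|\zeta(\frac12+it)|>Y$, respectively $|\zeta(\frac12+it)|<1/Y$. By (Z1) each has probability at least $\frac12-\eta-o(1)$.

We say that a zero $\xi$ is \emph{seen from} $t$ if $t<\Im\xi\le t+R/\Lambda$ and $|\Re\xi-\frac12|\le R/\Lambda$. Then $|z_\xi|\le2R$. The first condition holds for a set of $t$ of measure $R/\Lambda$. By (Z2) the second excludes $O(\cN(T)/R)$ zeros. By (Z3) the number of zeros seen from some point of $E_\pm$ is therefore at least
\begin{equation}\label{seen}
\frac\Lambda R\int_{E_\pm}n(t)\,dt-O\Bigl(\frac{\cN(T)}R\Bigr)
\ge\Bigl(\frac12-\eta-O\Bigl(\frac{\sqrt{\log R}}R\Bigr)\Bigr)\cN(T)
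\end{equation}
for large $T$.

Form the union of the open discs of radius $r/\Lambda$ about all zeros of $\zeta$. Call a component \emph{good} if its diameter is less than $\sqrt r/\Lambda$, the function $a$ is holomorphic near its closure, and $|\zeta|>|a|$ on its boundary. By Rouch\'e's theorem $\zeta$ and $\zeta+a$ have equally many zeros in a good component. We match them arbitrarily.

Let $\xi$ be seen from $t\in E_+$, and let $T$ be large. By Lemma \ref{local} its component consists of at most $K$ discs, so the diameter is at most $2Kr/\Lambda$. On the boundary $|\zeta|\ge K^{-1}Yr^K>K\ge|a|$. So the component is good. The matching does not depend on $R$ or $\eta$. Letting $R\to\infty$ and $\eta\to0$ in \eqref{seen} proves (2).

Now let $\xi$ be seen from $t\in E_-$. On the whole disc $|z|\le4R$ we have $|\zeta|\le K(12R)^K/Y<K^{-1}\le|a|$. So $\zeta+a$ has no zero within $2R/\Lambda$ of $\xi$. Since $R$ may be taken arbitrarily large and $\eta$ arbitrarily small, \eqref{seen} proves (3).
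\end{proof}

\section{Selberg's character $\chi_\alpha$ for $\Gamma_0(4)$}

Selberg's character of $\Gamma_0(4)/\{\pm1\}$ is given on the free generators by
\[
\chi_\alpha(U)=e(\alpha),\qquad\chi_\alpha\begin{pmatrix}1&0\\-4&1\end{pmatrix}=1 .
\]
It is congruent only for $\alpha\in\frac18\Z$ \cite{PS94}, \cite{FM12}. For $\alpha\notin\Z$ its only singular cusp is $0$. The involution $z\mapsto-1/(4z)$ normalizes $\Gamma_0(4)$ and moves this cusp to $\infty$ without changing the Selberg zeta function. To apply Theorem \ref{riemann} it remains to find the pole.

\subsection{The lowest eigenvalue}

\begin{lemma}\label{pole}
For $0<|\alpha|\le\frac1{100}$ the lowest eigenvalue for $\chi_\alpha$ is $\delta(1-\delta)$ with $0<\delta<\frac52|\alpha|$, and $\Phi$ has a pole at $1-\delta$.
\end{lemma}

\begin{proof}
We may assume $\alpha>0$. We use the symmetry $jz=\bar z/(2\bar z-1)$ of \cite{FM12}, which is the reflection in the circle $|z-\frac12|=\frac12$. The group generated by $U$ and $j$ is the free product $\Z*\Z/2$. Its fundamental domain
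\[
\mathcal F=\{0\le x\le1,\ |z-\tfrac12|\ge\tfrac12\}
\]
has area $\pi$. The character $U\mapsto e(\alpha)$, $j\mapsto1$ restricts to $\chi_\alpha$ on $\Gamma_0(4)$. So the function $e(\alpha z)$ on $\mathcal F$ extends to a continuous $\chi_\alpha$-automorphic function.

Put $k=4\pi\alpha$. The Dirichlet integral of this function over $\mathcal F$ is at most $\frac12k^2\int_0^\infty e^{-ky}dy=2\pi\alpha$. Splitting $\mathcal F$ at $y=\frac12$ and using $1-e^{-ky}\le\min(ky,1)$, we find that its squared norm on $\mathcal F$ is at least
\[
\pi-\tfrac12(\pi-2)k-k\bigl(1+\log(2/k)\bigr)>2.59 .
\]
Hence the bottom of the spectrum is an eigenvalue $\lambda<2.43\alpha$. It is positive since $\chi_\alpha$ is non-trivial. Write $\lambda=\delta(1-\delta)$ with $\delta<\frac12$. Then $\delta<\frac1{40}$, and so $\delta<\frac52\alpha$.

Move the singular cusp to $\infty$, and let $u$ be a normalized eigenfunction for $\lambda$. The region $y>\frac14$ embeds in the surface. It has area $4$, out of the total area $2\pi$. Apply Selberg's theorem to $|u|$. The component of $|u|$ orthogonal to the constants has squared norm at most $\frac{16}3\lambda<\frac2{15}$. So the mass of $u$ in $y>\frac14$ is at least
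\[
\Bigl(\sqrt{\tfrac2\pi\cdot\tfrac{13}{15}}-\sqrt{\tfrac2{15}}\Bigr)^2>0.14 .
\]
If the constant term of $u$ vanished, Wirtinger's inequality on the horocycles would bound this mass by $4\lambda/\pi^2<0.01$. Hence $a(u)\ne0$, and (E2) gives the pole.
\end{proof}

\subsection{The resonances of the deformed zeta function}

Theorem \ref{riemann} and Lemma \ref{pole} together give the following result.

\begin{corollary}
Let $0<|\alpha|\le\frac1{100}$, and let $\delta$ be as in Lemma \ref{pole}. Consider the zeros of $Z_{\Gamma_0(4),\chi_\alpha}$ with $T<\Im\beta\le2T$.
\begin{enumerate}
\item The half-plane $\Re\beta<\frac12-18|\alpha|$ contains $(1+o(1))\frac T\pi\log T$ of them. All but $o(T\log T)$ of these lie in any given strip about the line $\Re\beta=\frac14+\delta$.
\item Asymptotically one half of the zeros of $\zeta(2\beta-2\delta)$ at these heights, and no more, are matched one-to-one by zeros of $Z_{\Gamma_0(4),\chi_\alpha}$ within distance $\exp(-(\log\log T)^{1/3})/\log T$.
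\item The strip $\frac12-18|\alpha|\le\Re\beta<\frac12$ contains at least $(1-o(1))\frac T{7\pi}\log T$ of them.
\end{enumerate}
\end{corollary}

\begin{remark}
The zeta function of the finite index subgroup $\ker\chi_{1/n}$ is the product of the functions $Z_{\Gamma_0(4),\chi_{k/n}}$, $k\bmod n$. For $n\ge100$ it therefore contains a translated half of the Riemann zeros for each $k$ with $0<|k|\le n/100$. It also has $\gg T\log T$ resonances within $18/n$ of the critical line.
\end{remark}

\begin{remark}
The constants $\frac9{32}$, $7$ and $\frac1{100}$ come from the exponent $\frac{11}4$ in \eqref{meansq}, and we do not expect them to be optimal. For the resonances close to the critical line we obtain only the lower bound in part (3) of the corollary. The conjecture of Phillips and Sarnak predicts that for a non-congruent $\chi_\alpha$ their number is of order $T^2$. Our results do not decide this.
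\end{remark}

\end{document}
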